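\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{Null controllability of the Stefan problem in any dimension:\\ large data and arbitrary time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the classical one-phase Stefan problem, without surface tension or regularization, in a bounded domain of $\R^d$. The control is a heat source supported in an arbitrary open set. For initial states that are analytic near the interface, we prove that the temperature can be driven exactly to zero in any positive time. This is shown first for small data and then for data of any size and sign, while the interface stays as close as desired to its initial position. For $d\ge2$ the final interface cannot be prescribed freely, and we show that, locally, its harmonic moments are the only obstruction. The proof compares the system with a rapidly decaying target problem, through a transformation that does not depend on the motion of the domain.
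\end{abstract}

\section{Introduction}

The Stefan problem is the basic model of melting and solidification. In its one-phase version, a liquid fills a bounded domain $\Omega(t)\subset\R^d$, $d\ge1$, and the surrounding solid stays at the melting temperature $0$. Let $\nu$ be the outer normal of $\Omega(t)$ and $V$ the normal velocity of its boundary. The temperature $u$ satisfies
\begin{equation}\label{stefan}
\left\{
\begin{aligned}
\partial_tu-\Delta u&=f\,\mathbf 1_\omega &&\text{in }\Omega(t),\\
u&=0&&\text{on }\partial\Omega(t),\\
V&=-\kappa\,\partial_\nu u&&\text{on }\partial\Omega(t).
\end{aligned}
\right.
\end{equation}
The control $f$ acts in a fixed nonempty open set $\omega$. The coefficient $\kappa\ge0$ is constant on each component of the boundary, and components with $\kappa=0$ are fixed walls. The null controllability problem asks for a control such that $u(T)=0$, after which the system is at rest. No sign constraint is put on $u$. This is necessary, since the strong maximum principle prevents a nonnegative temperature from becoming zero outside $\omega$.

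\medskip

Most known results concern $d=1$. Fern\'andez-Cara, L\'imaco and de Menezes \cite{FLM} proved null controllability for small data. Local results were then obtained for two phases \cite{AFLS} and around nonzero trajectories \cite{BFS}. Boundary controls have been designed by flatness \cite{CLT}, and stabilizing feedbacks by backstepping \cite{KK}. In higher dimension, Demarque and Fern\'andez-Cara \cite{DF} treat small data in star-shaped plane domains with a regularized interface law. Geshkovski and Maity \cite{GM} study the problem with surface tension near a flat interface.

These works leave two questions open: null controllability for the true Stefan law when $d\ge2$, even for small data, and null controllability for large data. Two difficulties stand in the way. When $d\ge2$, the problem is ill-posed in spaces of finite regularity wherever the liquid recedes, and a standard null control gives no information on the sign of $V$. Moreover, fast null controls are very large, so one expects them to move the interface violently. We answer both questions positively, in every dimension, for initial states that are analytic near the interface. To our knowledge, no earlier null controllability result covers \eqref{stefan} in a general domain of dimension $d\geq 2$.

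\medskip

A related work is that of Cauvin-Vila, Ehrlacher and Hayat \cite{CEH}, who stabilize a diffusion system in a growing interval by backstepping. Their key observation is that the transformation to the target problem need not follow the domain: its kernel is computed once, on a fixed set, and then restricted. By tracking how the estimates depend on the domain, they can concatenate stronger and stronger controls on shrinking time intervals, as Coron and Nguyen \cite{CN} did on a fixed interval. Such a scheme suits free boundary problems, where the motion is not known in advance. We use a similar concatenation for small data. For large data we use the change of unknown $u\mapsto u-v$, where $v$ is a controlled solution of the heat equation on all of $\R^d$, computed once and restricted to $\Omega(t)$. This function may be huge inside the liquid, but it is tiny near the interface. The target problem is a Stefan problem whose heat lies in a thin layer along the boundary, where it dissipates quickly.

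Several other tools are borrowed. The function $v$ comes from a Runge-type argument \cite{Jones}, and Glass and Horsin \cite{GH} used Runge approximation to control curves in perfect fluids. We solve the free boundary problem with the Hanzawa transform \cite{Hanzawa}, the parameter trick of \cite{Angenent,EPS} and the Nirenberg--Nishida iteration \cite{Nirenberg,Nishida}. Time iteration in control goes back to Lebeau and Robbiano \cite{LR}; see \cite{ACU} for a quadratic version and \cite{Marbach} for an overview. Harmonic moments were introduced for Hele-Shaw flows by Richardson \cite{Richardson}.

\medskip

Section~\ref{sec:prelim} sets up the geometry and recalls the linear theory. The main results are stated in Section~\ref{sec:main}. Section~\ref{sec:approach} describes the transformation and the target problem, and Section~\ref{sec:proofs} contains the proofs. The appendices contain a linear lemma and a counterexample.

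\section{Preliminaries}\label{sec:prelim}

We parametrize the moving domain in Section~\ref{sec:geometry}, define analytic norms in Section~\ref{sec:norms}, and list the linear results that we use in Section~\ref{sec:linear}.

\medskip

\noindent\textbf{Notations:} Throughout, $\Omega\subset\R^d$ is a bounded connected open set with real-analytic boundary $\Gamma$, and $\omega\Subset\Omega$ is open and nonempty. Constants $C$ depend only on $\Omega$, $\omega$, $\kappa$ unless stated otherwise. We fix $\alpha=1/10$. The norms of the parabolic H\"older spaces $C^{\alpha/2,\alpha}$ and $C^{(1+\alpha)/2,1+\alpha}$ on $[0,t]\times\overline\Omega$ or $[0,t]\times\Gamma$ are written $\|\cdot\|_{\alpha,t}$ and $\|\cdot\|_{1+\alpha,t}$. For $E\subset\R^d$ we set $E[R]=\{z\in\CC^d:\dist(z,E)<R\}$. We use freely that a bounded map from an open subset of $\CC^d$ to a H\"older space is holomorphic as soon as its values at each point $(t,x)$ are.

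\subsection{Description of the moving domain}\label{sec:geometry}

Let $n$ be the outer normal of $\Omega$, $r$ the signed distance to $\Gamma$ (negative in $\Omega$) and $\pi$ the nearest-point projection onto $\Gamma$. Fix $r_0>0$ such that $r$ and $\pi$ are analytic in the collar $\{|r|<3r_0\}$ and this collar does not meet $\omega$. The point $\sigma+rn(\sigma)$ of the collar is written $(\sigma,r)$. Fix two cut-off functions with values in $[0,1]$: $\chi\in C_c^\infty(-r_0,r_0)$ equal to $1$ near $0$, and $\chi_1\in C_c^\infty(-2r_0,2r_0)$ equal to $1$ on $[-r_0,r_0]$.

For $h\in C^1(\Gamma)$ with $\|h\|_\infty\le r_1:=(2\|\chi'\|_\infty)^{-1}$, the map
\[
\Theta_h(\sigma,r)=(\sigma,\,r+\chi(r)h(\sigma)),
\]
extended by the identity, is a diffeomorphism of $\R^d$. We put $\Omega_h=\Theta_h(\Omega)$. Its boundary is the normal graph of $h$ over $\Gamma$.

\subsection{Analytic norms}\label{sec:norms}

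For small $\eta\in\R^d$, define diffeomorphisms of $\Gamma$ and of $\overline\Omega$ by
\[
\varphi_\eta(\sigma)=\pi(\sigma+\eta),\qquad
\Phi_\eta(\sigma,r)=(\varphi_{\chi_1(r)\eta}(\sigma),\,r),
\]
with $\Phi_\eta$ equal to the identity outside the collar. For real functions $h$ on $\Gamma$ and $U$ on $\overline\Omega$, set $h_\eta=h\circ\varphi_\eta$ and $U_\eta=U\circ\Phi_\eta$. When these families extend holomorphically to the ball $\{\eta\in\CC^d:|\eta|<\rho\}$, we keep the same notation and define
\[
|h|_\rho=\sup_{|\eta|<\rho}\|h_\eta\|_{C^\alpha(\Gamma)},\qquad
|h|'_\rho=\sup_{|\eta|<\rho}\|h_\eta\|_{C^{1+\alpha}(\Gamma)},\qquad
\|U\|_\rho=\sup_{|\eta|<\rho}\|U_\eta\|_{C^{1+\alpha}(\overline\Omega)}.
\]
Otherwise these quantities are $+\infty$. All radii $\rho$ below are small.

\begin{lemma}\label{lem:cauchy}
If $|h|_\rho<\infty$, then $h$ is real-analytic and, for $0<\rho'<\rho$ and every integer $m\geq0$,
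\[
|h|'_{\rho'}\le \frac{C}{\rho-\rho'}|h|_\rho,\qquad \|h\|_{C^m(\Gamma)}\le C_m\rho^{-m}|h|_\rho .
\]
\end{lemma}

\begin{proof}
For real $\eta$ we have $h_\eta(\sigma)=(h\circ\pi)(\sigma+\eta)$. Hence $h\circ\pi$ is analytic near $\Gamma$, and Cauchy's inequalities at $\eta=0$ give the second bound. The same formula shows that $\nabla_\Gamma h_\eta$ is the tangential part of $\nabla_\eta h_\eta$. This identity extends to complex $\eta$, in the sense of distributions on $\Gamma$, by analytic continuation. Cauchy's inequality in $C^\alpha(\Gamma)$ gives the first bound.
\end{proof}

\subsection{Main properties of the heat equation in a fixed domain}\label{sec:linear}

We use three classical facts.

\begin{itemize}
\item[(L1)] \emph{Schauder estimate} \cite[Chapters IV and VI]{Lieberman}. Let $0<t\le1$, $W^0|_\Gamma=0$ and $\beta(0)=0$. The problem $\partial_tW-\Delta W=\dive G+g$ in $(0,t)\times\Omega$, $W=\beta$ on $\Gamma$, $W(0)=W^0$, has a unique weak solution, and
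\[
\|W\|_{1+\alpha,t}\le C\big(\|W^0\|_{C^{1+\alpha}}+\|\beta\|_{1+\alpha,t}+\|G\|_{\alpha,t}+t^{2/5}\|g\|_\infty\big)
\]
with $C$ independent of $t$. To obtain the factor $t^{2/5}$, estimate the contribution of $g$ with the exponent $9/10$ in place of $\alpha$, and use that it vanishes at time $0$.

\item[(L2)] \emph{Interior analyticity.} There is $c_2>0$, depending only on $d$, with the following property. If $v$ solves the heat equation in $(t-R^2,t]\times B(x,R)$ and $|v|\le A$ there, then $v(t,\cdot)$ extends holomorphically to the complex ball of center $x$ and radius $2c_2R$, where it is bounded by $CA$.

\item[(L3)] \emph{Null controllability} \cite{FI,FG}. Let $\omega'\Subset\omega$ be a ball, $\|h\|_\infty\le r_1$, $\|h\|_{C^4}\le R$ and $0<\tau\le1$. For the Dirichlet heat equation in $\Omega_h$, every $y^0\in L^2(\Omega_h)$ is driven to $0$ in time $\tau$ by a control whose norm in $L^2((0,\tau)\times\omega')$ is at most $e^{C_R/\tau}\|y^0\|_{L^2}$.
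\end{itemize}

The constant in (L3) is uniform in $h$. Indeed, the domain enters the Carleman estimate only through a weight that is positive inside, zero on the boundary, and without critical points outside a fixed compact subset of $\omega'$. The constants depend on the $C^4$ norm of this weight and on a lower bound for its gradient outside that set. If $\psi$ is such a weight for $\Omega$, then $\psi\circ\Theta_h^{-1}$ is one for $\Omega_h$, with uniform bounds.

The following refinement is proved in Appendix~\ref{app:linear}.

\begin{lemma}\label{lem:control}
In the setting of (L3), let $F\in L^\infty(\omega)$. Then $y^0$ is driven to $0$ in time $\tau$ by a control $f\in L^\infty((0,\tau)\times\omega)$ such that
\[
\int_0^\tau f\,dt=F,\qquad \|f\|_\infty\le e^{C_R/\tau}\big(\|y^0\|_{L^2}+\|F\|_\infty\big).
\]
\end{lemma}

\section{Null controllability of the Stefan problem: main results}\label{sec:main}

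\subsection{Main definitions}

\begin{definition}[Classical solution]
Let $f\in L^\infty((0,T)\times\omega)$. A classical solution of \eqref{stefan} on $[0,T]$ consists of domains $\Omega(t)\Supset\omega$ and a function $u$ such that:
\begin{itemize}
\item[a)] $\Omega(t)=\Psi(t,\Omega)$, where $\Psi\in C^1([0,T]\times\R^d;\R^d)$ and each $\Psi(t,\cdot)$ is a diffeomorphism;
\item[b)] $u$ and $\nabla u$ are continuous on $\{(t,x):0\le t\le T,\ x\in\overline{\Omega(t)}\}$;
\item[c)] the heat equation holds in the sense of distributions and the boundary conditions hold pointwise.
\end{itemize}
\end{definition}

When $\Omega(t)=\Omega_{h(t)}$, we describe the solution by the pair $(h,U)$, where $U(t)=u(t)\circ\Theta_{h(t)}$.

\begin{definition}[Admissible temperature]
A function $u^0\in C^2(\overline\Omega)$ is admissible if it vanishes on $\Gamma$ and coincides near $\Gamma$ with a function that is real-analytic in a neighborhood of $\Gamma$.
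\end{definition}

\subsection{Main results}

The constant $c_0>0$ below depends only on $\Omega$ and $\omega$, and is fixed in Lemma~\ref{lem:moving}. We begin with small data.

\begin{theorem}\label{thm:local}
Let $0<\rho\le c_0$ and $0<T\le1$. There are $\eps_*,C_*>0$ with the following property. Assume that $|h^0|'_\rho\le c_0/4$, $U^0|_\Gamma=0$, $F\in L^\infty(\omega)$ and
\[
\eps:=\|U^0\|_\rho+\|F\|_\infty\le\eps_* .
\]
Then there are a control $f$ with $\int_0^Tf\,dt=F$ and a classical solution $(h,U)$ starting from $(h^0,U^0)$ such that $U(T)=0$ and
\begin{equation}\label{localbound}
\|f\|_\infty+\sup_{0\le t\le T}\Big(\|U(t)\|_{\rho/2}+|\partial_th(t)|_{\rho/2}+|h(t)-h^0|'_{\rho/2}\Big)\le C_*\eps .
\end{equation}
\end{theorem}

Our main result removes the smallness assumption.

\begin{theorem}\label{thm:global}
Let $u^0$ be admissible, let $T>0$ and $\gamma>0$, and let $m\geq1$ be an integer. There are a control $f\in L^\infty((0,T)\times\omega)$ and a classical solution of \eqref{stefan} such that
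\[
\Omega(0)=\Omega,\qquad u(0)=u^0,\qquad u(T)=0 .
\]
Moreover, for all $t\in[0,T]$ we have $\Omega(t)=\Omega_{h(t)}$, where $h(t)$ is real-analytic and $\|h(t)\|_{C^m(\Gamma)}\le\gamma$.
\end{theorem}

\begin{remark}
Analyticity is the natural setting when no sign condition is imposed on $\partial_\nu u^0$. It is also enough that the uncontrolled solution have an analytic boundary and an admissible temperature at one time $t_0<T$, since the theorem can be applied from $t_0$ on. Smooth melting solutions with nonvanishing interface speed become analytic in the space variables at positive times, see \cite{KN}.
\end{remark}

The last theorem describes the final domains that can be reached exactly.

\begin{theorem}\label{thm:shape}
Let $\kappa\equiv1$, $0<\rho\le c_0$ and $0<T\le1$. There is $\eps>0$ such that, if $u^0|_\Gamma=0$, $F\in L^\infty(\omega)$ and
\[
\|u^0\|_\rho+\|F\|_\infty+\|h^1\|_{C^{2d+8}(\Gamma)}\le\eps,
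\]
the following are equivalent:
\begin{itemize}
\item[i)] some classical solution with $\int_0^Tf\,dt=F$ and $\overline{\Omega(t)}\subset\{r<r_0\}$ goes from $(\Omega,u^0)$ to $(\Omega_{h^1},0)$ in time $T$;
\item[ii)] for every function $H$ harmonic in $\{r<r_0\}$,
\[
\int_{\Omega_{h^1}}H=\int_\Omega(1+u^0)H+\int_\omega FH .
\]
\end{itemize}
\end{theorem}

Appendix~\ref{app:failure} shows that these moment conditions are a real restriction when $d\ge2$. In particular, one cannot require $\Omega(T)=\Omega$ in Theorem~\ref{thm:global}, even for small data.

\section{Target problem approach}\label{sec:approach}

To prove Theorem~\ref{thm:global} we write $u=w+v$ during a short initial phase, where $v$ is defined on the whole space and carries the control. Section~\ref{sec:transf} treats the free boundary problem for $w$, which involves $v$ only near the interface. Section~\ref{sec:target} introduces the target problem, which corresponds to $v=0$, and Section~\ref{sec:field} provides $v$.

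\subsection{The transformed problem}\label{sec:transf}

For a function $k$ on $[0,t]\times\Gamma$, let
\[
Y_{\eta,k}(\sigma,r)=\big(\varphi_{\chi_1(r)\eta}(\sigma),\ r+\chi(r)k(\sigma)\big),
\]
extended by the identity. Then $\Theta_h\circ\Phi_\eta=Y_{\eta,h_\eta}$. Since $\pi$ and $n\circ\pi$ are analytic, the formula makes sense for small complex $\eta$ and $k$. We fix $K$ such that $|Y_{\eta,k}(x)-x|<K\rho$ whenever $|\eta|,|k|\le\rho$.

Let $\eta$ and $k$ be real, and write $Y=Y_{\eta,k}$, $J=\det DY$ and $a=(DY)^{-1}(DY)^{-T}$. For $W=w\circ Y$ we have
\[
(\Delta w)\circ Y=J^{-1}\dive(Ja\nabla W),\qquad (\partial_tw)\circ Y=\partial_tW-(DY)^{-1}\partial_tY\cdot\nabla W .
\]
The map $\Theta_h$ is triangular in the coordinates $(\sigma,r)$, so $J$ depends on $(x,\eta,k)$ but not on $\nabla_\Gamma k$. The Dirichlet problem for the heat equation in the moving domain therefore takes the form
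\begin{equation}\label{pulled}
\left\{
\begin{aligned}
\partial_tW-\dive(a\nabla W)-(b+c\,\partial_tk)\cdot\nabla W&=g&&\text{in }(0,t)\times\Omega,\\
W&=\beta&&\text{on }(0,t)\times\Gamma,\\
W(0)&=W^0&&\text{in }\Omega .
\end{aligned}
\right.
\end{equation}
Here $a$, $b$, $c$ are functions of $(x,\eta,k,\nabla_\Gamma k)$. They are smooth in $x$ and holomorphic in the other variables near $0$, and $a=I$, $b=0$ when those variables vanish. We use \eqref{pulled} for complex $\eta$ and $k$ as well.

Given $0<t\le\tau\le1$ and a function $k$ with $\partial_tk$ continuous, set
\[
N_t(k)=\sup_{s\le t}\|k(s)\|_{C^{1+\alpha}(\Gamma)}+\tau^{2/5}\sup_{s\le t}\|\partial_tk(s)\|_{C^\alpha(\Gamma)} .
\]

\begin{lemma}\label{lem:moving}
There is $c_0\in(0,r_1/2)$ with the following property. Let $0<t\le\tau\le1$, $|\eta|<2c_0$, $N_t(k)<2c_0$, $W^0|_\Gamma=0$ and $\beta(0)=0$. Then \eqref{pulled} has a unique solution $W=S(\eta,k)(W^0,\beta,g)$ in $C^{(1+\alpha)/2,1+\alpha}$, and
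\begin{equation}\label{movingbound}
\|W\|_{1+\alpha,t}\le C\big(\|W^0\|_{C^{1+\alpha}}+\|\beta\|_{1+\alpha,t}+t^{2/5}\|g\|_\infty\big).
\end{equation}
For these norms, the operator $S(\eta,k)$ is holomorphic in $(\eta,k)$. On the set $|\eta|\le c_0$, $N_t(k)\le c_0$ it is Lipschitz in $k$ for the norm $N_t$, uniformly in $t$ and $\tau$.
\end{lemma}

\begin{proof}
Apply the interpolation inequality $\|\cdot\|_{C^1}\le C\|\cdot\|_{C^{1+\alpha}}^{1-\alpha}\|\cdot\|_{C^\alpha}^\alpha$ to $k(s)-k(s')$. Since $|s-s'|\le\tau^{2/5}|s-s'|^{1/2}$, we get $\|k(s)-k(s')\|_{C^1}\le CN_t(k)|s-s'|^{\alpha/2}$. As $(1-\alpha)/2\ge2/5$, it follows that
\begin{equation}\label{Nt}
\|k\|_{1+\alpha,t}\le CN_t(k).
\end{equation}
Hence $\|a-I\|_{\alpha,t}+t^{2/5}\|b+c\,\partial_tk\|_\infty\le C(|\eta|+N_t(k))$. The coefficients are holomorphic in $(\eta,k)$ for these norms, because H\"older spaces are Banach algebras. For small $c_0$, (L1) and a Neumann series give existence, uniqueness, \eqref{movingbound} and holomorphy. The Lipschitz bound follows from Cauchy's inequality.
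\end{proof}

We now rewrite the Stefan law for $u=w+v$. On the interface $u=0$, so $\nabla u=(\partial_\nu u)\nu$. Also $V=(n\cdot\nu)\partial_th$. The law thus reads $\partial_th=-\kappa(n\cdot\nu)^{-2}\,n\cdot\nabla u$, where $(n\cdot\nu)^{-2}=|\nabla(r-h\circ\pi)|^2$. After composition with $Y$, it becomes $\partial_th_\eta=\cF(\eta,h_\eta)$, with
\begin{equation}\label{defF}
\cF(\eta,k)=-\kappa\,(an\cdot n)\,\partial_r\big(W+v\circ Y_{\eta,k}\big)\big|_\Gamma,\qquad
W=S(\eta,k)\big(W^0_\eta,\,-v\circ Y_{\eta,k},\,f\mathbf 1_\omega\big).
\end{equation}
The source is unchanged because $Y$ is the identity on $\omega$.

\begin{proposition}\label{prop:cauchy}
There is $c_1>0$ with the following property. Let $0<\tau\le1$ and $0<2\delta\le\rho\le c_0$. Let $|h^0|'_\rho\le c_0/2$, $W^0|_\Gamma=0$ and $f\in L^\infty((0,\tau)\times\omega)$. Assume that one of the following holds:
\begin{itemize}
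\item $v=0$;
\item $h^0=0$, and $v$ is smooth on $[0,\tau]\times\Gamma[K\rho]$, holomorphic in space, real at real points and zero at $t=0$.
\end{itemize}
Let $[v]$ be the supremum of $|\partial_t^i\nabla^jv|$ over that set and over $i\le1$, $j\le3$. Put
\[
M=\|W^0\|_\rho+\|f\|_\infty+[v],\qquad \mu=\frac\tau\delta+\tau^{2/5},
\]
and assume $\mu M\le c_1$. Then:
\begin{itemize}
\item[i)] There is a pair $(h,W)$ on $[0,\tau]$, starting from $(h^0,W^0)$, such that $w=W\circ\Theta_h^{-1}$ solves $\partial_tw-\Delta w=f\mathbf 1_\omega$ in $\Omega_{h(t)}$ and $w+v$ satisfies both boundary conditions of \eqref{stefan}. For $|\eta|<\rho-\delta$,
\begin{equation}\label{cauchybound}
\begin{gathered}
\sup_{t\le\tau}\|\partial_th_\eta(t)\|_{C^\alpha}+\|W_\eta\|_{1+\alpha,\tau}\le CM,\\
N_\tau(h_\eta-h^0_\eta)\le C\mu M\le \frac{c_0}2,\qquad \|h_\eta-h_\eta^0\|_\infty\le\rho .
\end{gathered}
\end{equation}
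\item[ii)] For fixed $\tau,\rho,\delta,f$, the solution depends continuously on the data $(h^0,W^0,v)$ that satisfy the assumptions. The data are measured by $|\cdot|'_\rho$, $\|\cdot\|_\rho$, $[\cdot]$, and the solution by $\sup_{|\eta|<\rho-\delta}\big(N_\tau(h_\eta)+\|W_\eta\|_{1+\alpha,\tau}\big)$.
\item[iii)] If $v=0$, it is the only classical solution with these data such that $h_\eta$ is holomorphic in $|\eta|<\rho-\delta$ with $N_\tau(h_\eta)\le c_0$.
\end{itemize}
\end{proposition}

The main content of the condition $\mu M\le c_1$ is that the displacement $\tau M$ of the interface must be small compared with the loss $\delta$ of radius of analyticity.

\subsection{Target problem}\label{sec:target}

Let $u^0$ be admissible and $0<T\le1$. Fix $\xi\in C^\infty(\R;[0,1])$ equal to $1$ on $[-2,\infty)$ and to $0$ on $(-\infty,-3]$. For a small thickness $\ell>0$, set
\begin{equation}\label{split}
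u^{0,\flat}=\xi(r/\ell)\,u^0,\qquad u^{0,\sharp}=u^0-u^{0,\flat},\qquad \tau=\ell^{9/8},\qquad T_1=\tau+T/3 .
\end{equation}
The function $u^{0,\sharp}$ is supported in $\{r\le-2\ell\}$, and we extend it by zero to $\R^d$. The target problem is \eqref{stefan} with initial state $(\Omega,u^{0,\flat})$. Its initial interface speed is that of the original problem, so it is not a small-data problem.

\begin{proposition}[Decay and null controllability of the target problem]\label{prop:target}
There are $\rho_1\in(0,c_0]$ and $C$, depending on $u^0$ and $T$ but not on $\ell$, with the following property. For small $\ell$, the target problem has a classical solution $(h^\flat,U^\flat)$ on $[0,T_1]$, with a control $f^\flat$ that vanishes on $(0,\tau)$, such that $U^\flat(T_1)=0$ and
\begin{align}
\|u^{0,\flat}\|_{\rho_1}+\sup_{0\le t\le\tau}|\partial_th^\flat(t)|_{\rho_1}&\le C\ell^{-1/10},\label{t1}\\
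\|U^\flat(\tau)\|_{\rho_1}+\|f^\flat\|_\infty+\sup_{\tau\le t\le T_1}|\partial_th^\flat(t)|_{\rho_1}&\le C\ell^{11/10},\label{t2}\\
\sup_{0\le t\le T_1}|h^\flat(t)|'_{\rho_1}&\le C\ell^{41/40}.\label{t3}
\end{align}
\end{proposition}

The interface thus moves by $o(\ell)$. This will allow us to perturb the target solution by a function $v$ whose radius of analyticity is only of order $\ell$.

\subsection{A control independent of the motion}\label{sec:field}

\begin{proposition}\label{prop:field}
Let $\ell$ be small and fixed. There are $f_j\in C_c^\infty((0,\tau/2)\times\omega)$ such that the bounded solutions of
\begin{equation}\label{field}
\partial_tv_j-\Delta v_j=f_j\quad\text{in }(0,\tau)\times\R^d,\qquad v_j(0)=u^{0,\sharp},
\end{equation}
have the following properties as $j\to\infty$.
\begin{itemize}
\item[i)] For $t\in[0,\tau]$, $v_j(t)$ extends holomorphically to $\Gamma[c_2\ell]$. The extension vanishes at $t=0$, and tends to $0$ with all its derivatives uniformly on $[0,\tau]\times\Gamma[c_2\ell]$.
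\item[ii)] $v_j(\tau)$ extends holomorphically to $\overline\Omega[c_2\ell]$, and tends to $0$ there uniformly with all its derivatives.
\end{itemize}
\end{proposition}

Problem \eqref{field} does not involve the interface. Like the kernel in \cite{CEH}, the same function $v_j$ serves for every motion of the domain that stays close to $\Gamma$.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:cauchy}}

\textbf{Step 1 (the map $\cF$).} Let $t\le\tau$ and $|\eta|<\rho$. Let $\mathcal B_t$ be the convex set of functions $k$ with $N_t(k)\le c_0$ and, if $v\ne0$, $\|k\|_\infty\le\rho$. For $k\in\mathcal B_t$ the expression \eqref{defF} is well defined, by the choice of $K$.

By the chain rule and \eqref{Nt}, the maps $k\mapsto v\circ Y_{\eta,k}|_\Gamma$ and $k\mapsto(\nabla v)\circ Y_{\eta,k}|_\Gamma$ are bounded and Lipschitz on $\mathcal B_t$, with constant $C[v]$, for the norms $\|\cdot\|_{1+\alpha,t}$ and $\|\cdot\|_{\alpha,t}$ respectively. Lemma~\ref{lem:moving} then gives, for $k,\tilde k\in\mathcal B_t$,
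\begin{equation}\label{lip}
\|\cF(\eta,k)\|_{\alpha,t}\le CM,\qquad
\|\cF(\eta,k)-\cF(\eta,\tilde k)\|_{\alpha,t}\le CM\,N_t(k-\tilde k).
\end{equation}
The values of $\cF(\eta,k)$ up to a given time depend only on the values of $k$ up to that time.

For real $h$ and $\eta$, the functions $W$ associated with $(\eta,h_\eta)$ and with $(0,h)$ are two pull-backs of the same solution of the Dirichlet problem in $\Omega_{h(t)}$. Therefore
\begin{equation}\label{cov}
\cF(\eta,h_\eta)=\cF(0,h)\circ\varphi_\eta .
\end{equation}
If $h_\eta$ is holomorphic in a ball with values in $\mathcal B_t$, the left-hand side is the holomorphic extension of the right-hand side to that ball.

\medskip

\textbf{Step 2 (iteration).} Set $p_0=0$ and
\[
h_j(t)=h^0+\int_0^tp_j\,ds,\qquad p_{j+1}=\cF(0,h_j),\qquad
\rho_j(t)=\rho-\frac{\delta t}{2\tau}-\frac\delta2(1-2^{-j}).
\]
Note that $\rho_j-\rho_{j+1}=2^{-j-2}\delta$ and $\rho_j(t)\ge\rho-\delta+2^{-j-1}\delta$. Define
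\[
\lambda_j=\sup\Big\{\frac{\rho_j(t)-\rho'}{\delta}\,|p_{j+1}(t)-p_j(t)|_{\rho'}\ :\ t\le\tau,\ \rho-\delta\le\rho'<\rho_j(t)\Big\}.
\]
Let $C_0$ be the constant in \eqref{lip}. We prove by induction that $\lambda_j\le C_0M4^{-j}$ and that, for each $t$, the family $h_{j,\eta}|_{[0,t]}$ is holomorphic in $|\eta|<\rho_j(t)$ with values in $\mathcal B_t$. For $j=0$ this follows from \eqref{lip} and \eqref{cov}.

Assume the claim up to rank $j$. Let $s\le t$ and $\rho-\delta\le\rho'<\rho_j(t)$. Lemma~\ref{lem:cauchy}, used between the radii $\rho'$ and $(\rho'+\rho_j(s))/2$, gives
\[
|p_{j+1}(s)-p_j(s)|'_{\rho'}\le\frac{C\delta\lambda_j}{(\rho_j(s)-\rho')^2}.
\]
Integrate in $s$, recalling that $\rho_j$ has slope $-\delta/(2\tau)$. Bound the time derivative directly by the definition of $\lambda_j$. This yields, for $|\eta|<\rho'$,
\begin{equation}\label{incr}
N_t(h_{j+1,\eta}-h_{j,\eta})\le \frac{C\mu\,\delta\lambda_j}{\rho_j(t)-\rho'},\qquad
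\sup_{[0,t]\times\Gamma}|h_{j+1,\eta}-h_{j,\eta}|\le\frac{\tau\,\delta\lambda_j}{\rho_j(t)-\rho'} .
\end{equation}
With $\rho'=\rho_{j+1}(t)$, the right-hand sides are at most $C\mu M2^{-j}$ and $C\tau M2^{-j}$. The same bounds hold at the lower ranks. Summing them, we find for $|\eta|<\rho_{j+1}(t)$
\[
N_t(h_{j+1,\eta}-h^0_\eta)\le C\mu M\le\frac{c_0}2,\qquad
\sup_{[0,t]\times\Gamma}|h_{j+1,\eta}-h^0_\eta|\le C\tau M\le Cc_1\delta\le\rho,
\]
provided $c_1$ is small. Thus $h_{j+1,\eta}\in\mathcal B_t$. Now \eqref{lip}, \eqref{cov} and \eqref{incr} give $\lambda_{j+1}\le C\mu M\lambda_j\le\lambda_j/4$, which closes the induction.

\medskip

\textbf{Step 3 (conclusion).} We have $\sup_t|p_{j+1}(t)-p_j(t)|_{\rho-\delta}\le 2^{j+1}\lambda_j\le CM2^{-j}$. By \eqref{incr}, $h_{j,\eta}$ converges for the norm $N_\tau$, uniformly in $|\eta|<\rho-\delta$. The limit satisfies $\partial_th_\eta=\cF(\eta,h_\eta)$. Together with Lemma~\ref{lem:moving}, this proves i).

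By induction and Lemma~\ref{lem:cauchy}, each iterate depends continuously on the data, uniformly in $t\le\tau$ and $|\eta|<\rho_j(t)$. The convergence is uniform with respect to the data, so ii) follows.

For iii), the maximum principle shows that the temperature of a classical solution is determined by $h$ and the data. Hence $\partial_th=\cF(0,h)$, and $\partial_th_\eta=\cF(\eta,h_\eta)$ by analytic continuation. Given two such solutions $h$ and $\tilde h$, set $\rho_*(t)=\rho-\delta-\delta t/(2\tau)$ and
\[
\lambda=\sup\Big\{\frac{\rho_*(t)-\rho'}{\delta}\,|\partial_t(h-\tilde h)(t)|_{\rho'}\ :\ t\le\tau,\ \rho-2\delta<\rho'<\rho_*(t)\Big\}<\infty .
\]
The computation of Step 2 gives $\lambda\le\lambda/4$. Thus $h=\tilde h$. \qed

\subsection{Proof of Theorem~\ref{thm:local}}

In this proof, constants may depend on $\rho$ and $T$. For $m\geq0$, set
\[
t_m=\frac{mT}{m+1},\qquad \tau_m=t_{m+1}-t_m,\qquad \rho_m=\frac\rho2(1+2^{-m}),\qquad \delta_m=\rho_m-\rho_{m+1}.
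\]
Then $1/\tau_m\le C(m+1)^2$ and $\mu_m:=\tau_m/\delta_m+\tau_m^{2/5}\le C2^m$. We construct the solution on the successive intervals $[t_m,t_{m+1}]$ so that
\begin{equation}\label{induction}
|h(t_m)|'_{\rho_m}\le c_0/2,\qquad \|U(t_m)\|_{\rho_m}\le\eps e^{-m^3}.
\end{equation}
This holds for $m=0$. Assume that it holds up to rank $m$.

By Lemma~\ref{lem:cauchy}, $h(t_m)$ is bounded in $C^4$ independently of $m$. Apply Lemma~\ref{lem:control} in the \emph{frozen} domain $\Omega_{h(t_m)}$, with initial value $u(t_m)$ and duration $\tau_m$. Prescribe the time integral $F$ if $m=0$, and $0$ otherwise. The resulting control $f_m$ satisfies
\begin{equation}\label{Mm}
M_m:=\|U(t_m)\|_{\rho_m}+\|f_m\|_\infty\le\eps\, e^{C(m+1)^2-m^3}.
\end{equation}
In particular $\sum_{i\le m}\mu_iM_i\le C\eps$, with $C$ independent of $m$.

For small $\eps_*$, Proposition~\ref{prop:cauchy} applies with $v=0$, control $f_m$ and parameters $(\tau_m,\rho_m,\delta_m)$. It extends the solution to $[t_m,t_{m+1}]$. On this interval, \eqref{cauchybound} gives
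\[
|h(t)-h^0|'_{\rho_{m+1}}\le C\sum_{i\le m}\mu_iM_i\le C\eps\le c_0/4 .
\]
This is the first half of \eqref{induction} at rank $m+1$.

For the second half, compare on $[t_m,t_{m+1}]$ the two functions
\[
U_\eta=S(\eta,h_\eta)\big(U(t_m)_\eta,0,f_m\big),\qquad
Z_\eta=S\big(\eta,h(t_m)_\eta\big)\big(U(t_m)_\eta,0,f_m\big).
\]
For real $\eta$, $Z_\eta$ is the pull-back of the controlled solution in the frozen domain, so $Z_\eta(t_{m+1})=0$. By holomorphy this holds for all $|\eta|<\rho_m$. The Lipschitz bound of Lemma~\ref{lem:moving} and \eqref{cauchybound} then give
\[
\|U(t_{m+1})\|_{\rho_{m+1}}\le C\mu_mM_m^2\le\eps^2e^{C(m+1)^2-2m^3}.
\]
The right-hand side is at most $\eps e^{-(m+1)^3}$ provided
\[
\eps_*\le\inf_{m\ge0}\exp\big(2m^3-(m+1)^3-C(m+1)^2\big),
\]
and this infimum is positive. The induction is complete.

The functions $U$, $\nabla U$ and $\nabla_\Gamma h$ are continuous at the times $t_m$. By the Stefan law, so is $\partial_th$. By \eqref{cauchybound} and \eqref{Mm}, $\|U(t)\|_{\rho/2}$ and $|\partial_th(t)|_{\rho/2}$ tend to $0$ as $t\to T$, and $h(t)$ converges for $|\cdot|'_{\rho/2}$. We obtain a classical solution on $[0,T]$ with $U(T)=0$ and $\int_0^Tf\,dt=F$, and it satisfies \eqref{localbound}. \qed

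\subsection{Proof of Proposition~\ref{prop:target}}

Constants may now depend on $u^0$ and $T$, but not on $\ell$.

\medskip

\textbf{Step 1 (free evolution).} Since $u^0$ is admissible, there is $\rho_0\in(0,c_0]$ such that, in a fixed neighborhood of $\Gamma$, the family $u^0\circ\Phi_\eta$ is holomorphic in $|\eta|<\rho_0$ and bounded in $C^2$. It vanishes on $\Gamma$, so it is $O(|r|)$. As $\Phi_\eta$ preserves $r$, we have $u^{0,\flat}_\eta=\xi(r/\ell)\,u^0\circ\Phi_\eta$. This function is $O(\ell)$ in $C^0$, $O(1)$ in $C^1$ and $O(1/\ell)$ in $C^2$. By interpolation,
\[
\|u^{0,\flat}\|_{\rho_0}\le C\ell^{-1/10}.
\]
Apply Proposition~\ref{prop:cauchy} on $[0,\tau]$ with $h^0=0$, $f=0$, $v=0$, $\rho=\rho_0$ and $\delta=\rho_0/2$. This is possible for small $\ell$, since $\mu M\le C\ell^{9/20-1/10}$. The solution satisfies
\begin{equation}\label{free}
\sup_{t\le\tau}\big(\|U^\flat(t)\|_{\rho_0/2}+|\partial_th^\flat(t)|_{\rho_0/2}\big)\le C\ell^{-1/10},\qquad
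\sup_{t\le\tau}|h^\flat(t)|_{\rho_0/2}\le C\ell^{41/40}.
\end{equation}
In particular the liquid stays inside $D=\{r<\ell\}$.

\medskip

\textbf{Step 2 (decay for real $\eta$).} Let $G_D$ be the Dirichlet heat kernel of $D$. For $t\le1$,
\begin{equation}\label{kernel}
0\le G_D(t,x,y)\le C\dist(y,\partial D)\,t^{-(d+1)/2}e^{-|x-y|^2/(8t)}.
\end{equation}
Indeed, $G_D$ is bounded by the heat kernel of $\R^d$, which suffices when $\dist(y,\partial D)\ge\sqrt t$. Otherwise, apply the boundary Lipschitz estimate to $G_D(\cdot,x,\cdot)$ in $(t/2,t]\times(D\cap B(y,2\sqrt t))$. Its constant depends only on the radius of the exterior balls of $D$, which is bounded below uniformly in $\ell$.

On the support of $u^{0,\flat}$ we have $|u^{0,\flat}|\le C\ell$ and $\dist(\cdot,\partial D)\le4\ell$. The integral of the Gaussian in \eqref{kernel} over the layer $\{-3\ell\le r\le0\}$ is at most $C\ell t^{(d-1)/2}$. The maximum principle in the moving domain therefore gives
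\[
\|U^\flat(t)\|_\infty\le\sup_x\int_\Omega G_D(t,x,y)|u^{0,\flat}(y)|\,dy\le C\ell^3/t .
\]
Let $\zeta(t)$ vanish on $[0,\tau/2]$, with $\zeta(\tau)=1$ and $|\zeta'|\le C/\tau$. The function $\zeta U^\flat_\eta$ solves \eqref{pulled} with zero initial and boundary data and with $g=\zeta'U^\flat_\eta$. For real $|\eta|<\rho_0/2$, estimate \eqref{movingbound} yields
\begin{equation}\label{realdecay}
\|U^\flat_\eta(\tau)\|_{C^{1+\alpha}}\le C\tau^{2/5}\cdot\frac1\tau\cdot\frac{\ell^3}\tau=C\ell^{6/5}.
\end{equation}

\medskip

\textbf{Step 3 (decay for complex $\eta$).} Let $\rho_1\le\rho_0/16$, and let $\eta=\eta'+i\eta''$ with $|\eta|<4\rho_1$ and $\eta''\ne0$. Put $\eta(z)=\eta'+z\rho_0\eta''/(4|\eta''|)$. The function $z\mapsto\log\|U^\flat_{\eta(z)}(\tau)\|_{C^{1+\alpha}}$ is subharmonic in the unit disc. It is bounded by means of \eqref{free} in the disc, and by means of \eqref{realdecay} on the real diameter.

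We have $\eta=\eta(z_0)$ for $z_0=4i|\eta''|/\rho_0$. Fix $\rho_1$ so small that, in the upper half disc, the harmonic measure of the diameter seen from any such $z_0$ is at least $12/13$. The two-constants theorem gives
\[
\|U^\flat(\tau)\|_{4\rho_1}\le C\ell^{\frac65\cdot\frac{12}{13}-\frac1{10}\cdot\frac1{13}}=C\ell^{11/10}.
\]

\medskip

\textbf{Step 4 (null control).} By \eqref{free} and Lemma~\ref{lem:cauchy}, $|h^\flat(\tau)|'_{4\rho_1}\le c_0/4$ for small $\ell$. Apply Theorem~\ref{thm:local} from time $\tau$, with radius $4\rho_1$, duration $T/3$ and $F=0$. Its constants do not depend on $\ell$. We obtain $U^\flat(T_1)=0$, and \eqref{t1}--\eqref{t2} hold even with the radius $2\rho_1$. Integrating in time and applying Lemma~\ref{lem:cauchy} gives \eqref{t3}. \qed

\subsection{Proof of Proposition~\ref{prop:field}}

For small $\ell$, the set $O=\{r<-\ell\}$ is diffeomorphic to $\Omega$, hence connected. It contains $\omega$ and the support of $u^{0,\sharp}$. Consider the compact set
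\[
E=\big([0,\tau]\times\{|r|\le\ell\}\big)\cup\big([\tau/2,\tau]\times\{r\le\ell\}\big).
\]
Let $\mathcal R\subset C(E)$ be the space of restrictions of the whole-space solutions with zero initial value and source in $C_c^\infty((0,\tau/2)\times\omega)$. We claim that $e^{t\Delta}u^{0,\sharp}$ belongs to the closure of $\mathcal R$.

Let $\mathfrak m$ be a finite signed measure on $E$ that annihilates $\mathcal R$. Let $G$ be the heat kernel of $\R^d$, extended by $0$ to nonpositive times, and set
\[
\psi(s,y)=\int_EG(t-s,x-y)\,d\mathfrak m(t,x).
\]
Outside $E$, this function is smooth and solves the backward heat equation, so it is analytic in $y$. The set $[0,\tau/2)\times O$ does not meet $E$. By Fubini's theorem, $\psi=0$ in $(0,\tau/2)\times\omega$. By connectedness and continuity, $\psi=0$ in $[0,\tau/2)\times O$. Consequently
\[
\int_Ee^{t\Delta}u^{0,\sharp}\,d\mathfrak m=\int_O\psi(0,y)\,u^{0,\sharp}(y)\,dy=0,
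\]
and the claim follows from the Hahn--Banach theorem.

We can thus choose $f_j$ so that $v_j\to0$ uniformly on $E$. Extended by $0$ to negative times, $v_j$ solves the homogeneous heat equation in $(-\infty,\tau]\times\{|r|<\ell\}$. Property (L2) with $R=\ell$, Cauchy's inequalities and the relation $\partial_tv_j=\Delta v_j$ give i). Since $\ell^2\le\tau/2$, the same argument in the cylinders $(\tau-\ell^2,\tau]\times B(x,\ell)$, $x\in\overline\Omega$, gives ii). \qed

\subsection{Proof of Theorem~\ref{thm:global}}

A state with zero temperature is stationary when $f=0$, so we may assume $T\le1$.

\medskip

\textbf{Step 1 (choice of $\ell$).} Set $\rho=c_2\ell/K$, which is less than $\rho_1$ for small $\ell$. We check the condition $\mu M\le c_1$ along the target solution, at this small radius.
\begin{itemize}
\item On $[0,\tau]$, take the radius $\rho$ and the loss $\rho/2$. By \eqref{t1},
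\[
\mu M\le C(\ell^{1/8}+\ell^{9/20})\,\ell^{-1/10}\le C\ell^{1/40}.
\]
\item On $[\tau,T_1]$, take the radius $\rho/2$ and the loss $\rho/4$. By \eqref{t2},
\[
\mu M\le C\ell^{-1}\ell^{11/10}=C\ell^{1/10}.
\]
\end{itemize}
By \eqref{t1}--\eqref{t3}, on each of the two intervals the norm $N$ of $h^\flat_\eta$ tends to $0$ with $\ell$, uniformly in $|\eta|<\rho_1$.

Fix $\ell$ so small that both values of $\mu M$ are at most $c_1/2$, that these norms are at most $c_0/8$, that $\tau<T/3$, and that $\sup_t\|h^\flat(t)\|_{C^m}\le\gamma/2$. The last condition can be met by \eqref{t3} and Lemma~\ref{lem:cauchy}. By Proposition~\ref{prop:cauchy} iii), on each interval the target solution is the one that Proposition~\ref{prop:cauchy} produces with these parameters. From now on, only $j$ varies.

\medskip

\textbf{Step 2 (the interval $[0,\tau]$).} Let $f_j$, $v_j$ be given by Proposition~\ref{prop:field}. Since $K\rho=c_2\ell$, we have $[v_j]\to0$. For large $j$, Proposition~\ref{prop:cauchy} applies with $h^0=0$, $W^0=u^{0,\flat}$, $f=0$ and $v=v_j$. Call the solution $(h_j,W_j)$, and set
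\[
u_j=W_j\circ\Theta_{h_j}^{-1}+v_j\qquad\text{in }\Omega_{h_j(t)} .
\]
This is a classical solution of \eqref{stefan} with control $f_j$ and initial temperature $u^{0,\flat}+u^{0,\sharp}=u^0$.

By Proposition~\ref{prop:cauchy} ii), $(h_j,W_j)$ converges to $(h^\flat,U^\flat)$ at the radius $\rho/2$. The pull-back $U_j=u_j\circ\Theta_{h_j}$ vanishes on $\Gamma$, and for $|\eta|<\rho/2$
\[
U_{j,\eta}(\tau)=W_{j,\eta}(\tau)+v_j(\tau)\circ Y_{\eta,h_{j,\eta}(\tau)} .
\]
By \eqref{cauchybound}, the maps $Y$ in this formula are bounded in $C^{1+\alpha}$ and take values in $\overline\Omega[K\rho]$. Proposition~\ref{prop:field} ii) shows that the last term tends to $0$ in $C^{1+\alpha}$, uniformly in $\eta$. Hence
\[
\sup_{t\le\tau}|h_j(t)-h^\flat(t)|'_{\rho/2}+\|U_j(\tau)-U^\flat(\tau)\|_{\rho/2}\longrightarrow0 .
\]

\medskip

\textbf{Step 3 (the interval $[\tau,T_1]$).} Restart from $(h_j(\tau),U_j(\tau))$, with $v=0$ and the control $f^\flat$. By Step 1, Proposition~\ref{prop:cauchy} applies for large $j$. Since $U^\flat(T_1)=0$, its part ii) gives
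\[
\sup_{\tau\le t\le T_1}|h_j(t)-h^\flat(t)|'_{\rho/4}+\|U_j(T_1)\|_{\rho/4}\longrightarrow0 .
\]

\medskip

\textbf{Step 4 (the interval $[T_1,T]$).} For large $j$, the state $(h_j(T_1),U_j(T_1))$ satisfies the assumptions of Theorem~\ref{thm:local} with radius $\rho/4$, duration $T-T_1$ and $F=0$. That theorem brings the temperature to zero at time $T$.

The three pieces form a classical solution, because $u$, $\nabla u$ and $\nabla_\Gamma h$, and therefore $\partial_th$, are continuous at the junctions. The control is bounded. By Lemma~\ref{lem:cauchy}, each $h_j(t)$ is analytic. The same lemma, Steps 2 and 3, and \eqref{localbound} give
\[
\limsup_{j\to\infty}\ \sup_{t\le T}\|h_j(t)\|_{C^m}\le\gamma/2 .
\]
Any sufficiently large $j$ proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:shape}}

Consider a classical solution with $\kappa\equiv1$, and let $H$ be harmonic in an open set that contains every $\overline{\Omega(t)}$. The space-time vector field $\big((1+u)H,\ u\nabla H-H\nabla u\big)$ is continuous up to the boundary and has divergence $f\mathbf 1_\omega H$. Its flux through the lateral boundary is proportional to $(V+\partial_\nu u)H=0$. The divergence theorem gives
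\begin{equation}\label{moments}
\int_{\Omega(T)}(1+u(T))H=\int_{\Omega(0)}(1+u(0))H+\int_0^T\!\!\int_\omega fH .
\end{equation}
Thus i) implies ii).

Assume ii). Theorem~\ref{thm:local} with $h^0=0$ provides a solution with $\int_0^Tf\,dt=F$ and $u(T)=0$. Its final interface $h=h(T)$ satisfies $\|h\|_{C^{2d+8}}\le C\eps$, where constants now depend on $\rho$ and $T$. It remains to show that $g=h^1-h$ vanishes. By \eqref{moments} and ii),
\begin{equation}\label{same}
\int_{\Omega_{h^1}}H=\int_{\Omega_h}H
\end{equation}
for every $H$ harmonic in $\{r<r_0\}$.

Suppose $g\ne0$, and put $s=2\|g\|_\infty$. Both domains are relatively compact in $\Omega_{h+s}$, and $\{r<r_0\}\setminus\Omega_{h+s}$ has no compact component. By Runge's theorem for harmonic functions, \eqref{same} holds for every $H$ harmonic in $\Omega_{h+s}$.

Choose $H$ with boundary values $H(\sigma,h(\sigma)+s)=g(\sigma)$. Elliptic Schauder estimates give $\|\nabla H\|_\infty\le C\|g\|_{C^2}$. Hence $H(\sigma,r)=g(\sigma)+O(\|g\|_{C^2}^2)$ for $r$ between $h(\sigma)$ and $h^1(\sigma)$. The volume element $q(\sigma,r)$ of the collar is bounded above and below, so
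\[
0=\int_\Gamma\int_{h(\sigma)}^{h^1(\sigma)}Hq\,dr\,d\sigma\ \ge\ C^{-1}\|g\|_{L^2}^2-C\|g\|_{C^2}^3 .
\]
The Gagliardo--Nirenberg inequality on $\Gamma$ gives $\|g\|_{C^2}\le C\|g\|_{L^2}^{3/4}\|g\|_{C^{2d+8}}^{1/4}$. It follows that $1\le C\|g\|_{L^2}^{1/4}\|g\|_{C^{2d+8}}^{3/4}\le C\eps$, which is false for small $\eps$. \qed

\section*{Conclusion and perspectives}

For states that are analytic near the interface, the one-phase Stefan problem is null controllable in any dimension, in any time and from any open set, whatever the size of the temperature. The large part of the control is computed without knowing the motion of the domain, and its effect on the interface is arbitrarily small. Near a rest state, the reachable final domains are determined by their harmonic moments. Several questions remain.

\begin{itemize}
\item Proposition~\ref{prop:field} is not quantitative, so Theorem~\ref{thm:global} gives no bound on the cost of the control. A quantitative Runge theorem should provide one.
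\item The control of Theorem~\ref{thm:local} is a sampled feedback, while that of Theorem~\ref{thm:global} is open-loop during its first two phases. A global feedback law remains to be found.
\item We have kept the interface near its initial position. It is natural to ask whether it can approach, in short time, any shape obtained from $\Omega$ by a smooth expansion.
\end{itemize}

\appendix

\section{Null controls with a prescribed time integral}\label{app:linear}

We prove Lemma~\ref{lem:control}. On $(0,\tau/2)$, take $f=2F/\tau$. This leads to a state $y^1$ with $\|y^1\|_{L^2}\le\|y^0\|_{L^2}+C\|F\|_\infty$. It remains to drive $y^1$ to $0$ in time $s=\tau/2$ by a bounded control with zero time integral.

Let $Z^0\in H^1_0(\Omega_h)$ solve $\Delta Z^0=y^1$, so that $\|Z^0\|_{L^2}\le C\|y^1\|_{L^2}$. Let $Z_1$ be the uncontrolled solution starting from $Z^0$. By (L3), there is a solution $Z_2$ starting from $Z^0$ that vanishes for $t\ge2s/3$, with a control supported in $[s/3,2s/3]\times\overline{\omega'}$ of $L^2$ norm at most $e^{C_R/s}\|Z^0\|_{L^2}$.

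Take $\theta\in C_c^\infty(\omega)$ equal to $1$ near $\overline{\omega'}$. Take a smooth $\zeta(t)$ equal to $1$ on $[0,s/3]$ and to $0$ on $[2s/3,s]$, with $|\zeta^{(i)}|\le C_is^{-i}$. Then $Z=(1-\theta)Z_2+\theta\zeta Z_1$ solves the Dirichlet heat equation with source
\[
g=\theta\zeta'Z_1+2\nabla\theta\cdot\nabla(Z_2-\zeta Z_1)+(\Delta\theta)(Z_2-\zeta Z_1).
\]
This source is supported in $[s/3,2s/3]\times\omega$. It involves $Z_1$ and $Z_2$ only at interior points near which they solve the homogeneous equation. By interior estimates, $g$ is smooth and $\|\partial_tg\|_\infty\le e^{C_R/s}\|y^1\|_{L^2}$, after increasing $C_R$.

Finally, $y=\partial_tZ$ solves the Dirichlet heat equation with control $\partial_tg$, whose time integral is zero. It satisfies $y(0)=\Delta Z^0=y^1$ and $y(s)=0$. \qed

\section{Failure of the exact controllability of the interface}\label{app:failure}

\begin{proposition}
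Let $d\ge2$ and $\kappa\equiv1$. There is a nonnegative function $\vartheta\in C_c^\infty(\Omega)$ with the following property. For every domain $\Omega'$, there is at most one $A\in\R$ such that a classical solution joins $(\Omega,A\vartheta)$ to $(\Omega',0)$ in finite time. In particular, $(\Omega,A\vartheta)$ cannot be driven to $(\Omega,0)$ unless $A=0$.
\end{proposition}

\begin{proof}
Since $\omega\Subset\Omega$, there is $x^*\in\Omega$ with $x_1^*>L:=\sup_{x\in\omega}x_1$. Let $\vartheta$ be radial about $x^*$, with integral $1$. Suppose that $A$ and $A'$ both have the stated property, with controls $f$ and $f'$. Subtract the two identities \eqref{moments} for the harmonic function $H=e^{\lambda(x_1+ix_2)}$, $\lambda>0$. By the mean value property,
\[
|A-A'|\,e^{\lambda x_1^*}\le\big(\|f\|_{L^1}+\|f'\|_{L^1}\big)e^{\lambda L}.
\]
Letting $\lambda\to\infty$ gives $A=A'$.
\end{proof}

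\begin{thebibliography}{99}

\bibitem{ACU} F. Alabau-Boussouira, P. Cannarsa, C. Urbani. Exact controllability to eigensolutions for evolution equations of parabolic type via bilinear control. \emph{NoDEA Nonlinear Differential Equations Appl.} 29, 2022.

\bibitem{Angenent} S. B. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115, 1990.

\bibitem{AFLS} R. K. C. Ara\'ujo, E. Fern\'andez-Cara, J. L\'imaco, D. A. Souza. Remarks on the control of two-phase Stefan free-boundary problems. \emph{SIAM J. Control Optim.} 60, 2022.

\bibitem{BFS} J. A. B\'arcena-Petisco, E. Fern\'andez-Cara, D. A. Souza. Exact controllability to the trajectories of the one-phase Stefan problem. \emph{J. Differential Equations} 376, 2023.

\bibitem{CEH} J. Cauvin-Vila, V. Ehrlacher, A. Hayat. Boundary stabilization of one-dimensional cross-diffusion systems in a moving domain: linearized system. \emph{J. Differential Equations} 350, 2023.

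\bibitem{CLT} B. Colle, J. Loh\'eac, T. Takahashi. Controllability of the Stefan problem by the flatness approach. \emph{Systems Control Lett.} 174, 2023.

\bibitem{CN} J.-M. Coron, H.-M. Nguyen. Null controllability and finite time stabilization for the heat equations with variable coefficients in space in one dimension via backstepping approach. \emph{Arch. Ration. Mech. Anal.} 225, 2017.

\bibitem{DF} R. Demarque, E. Fern\'andez-Cara. Local null controllability of one-phase Stefan problems in 2D star-shaped domains. \emph{J. Evol. Equ.} 18, 2018.

\bibitem{EPS} J. Escher, J. Pr\"uss, G. Simonett. Analytic solutions for a Stefan problem with Gibbs--Thomson correction. \emph{J. Reine Angew. Math.} 563, 2003.

\bibitem{FG} E. Fern\'andez-Cara, S. Guerrero. Global Carleman inequalities for parabolic systems and applications to controllability. \emph{SIAM J. Control Optim.} 45, 2006.

\bibitem{FLM} E. Fern\'andez-Cara, J. L\'imaco, S. B. de Menezes. On the controllability of a free-boundary problem for the 1D heat equation. \emph{Systems Control Lett.} 87, 2016.

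\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov. \emph{Controllability of Evolution Equations}. Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GM} B. Geshkovski, D. Maity. Control of the Stefan problem in a periodic box. \emph{Math. Models Methods Appl. Sci.} 33, 2023.

\bibitem{GH} O. Glass, T. Horsin. Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches. \emph{J. Math. Pures Appl.} 93, 2010.

\bibitem{Hanzawa} E.-I. Hanzawa. Classical solutions of the Stefan problem. \emph{T\^ohoku Math. J.} 33, 1981.

\bibitem{Jones} B. F. Jones, Jr. An approximation theorem of Runge type for the heat equation. \emph{Proc. Amer. Math. Soc.} 52, 1975.

\bibitem{KN} D. Kinderlehrer, L. Nirenberg. Analyticity at the boundary of solutions of nonlinear second-order parabolic equations. \emph{Comm. Pure Appl. Math.} 31, 1978.

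\bibitem{KK} S. Koga, M. Krstic. \emph{Materials Phase Change PDE Control \& Estimation}. Birkh\"auser, 2020.

\bibitem{LR} G. Lebeau, L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20, 1995.

\bibitem{Lieberman} G. M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Marbach} F. Marbach. Time-iteration methods for controllability. arXiv:2602.19272, 2026.

\bibitem{Nirenberg} L. Nirenberg. An abstract form of the nonlinear Cauchy--Kowalewski theorem. \emph{J. Differential Geom.} 6, 1972.

\bibitem{Nishida} T. Nishida. A note on a theorem of Nirenberg. \emph{J. Differential Geom.} 12, 1977.

\bibitem{Richardson} S. Richardson. Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel. \emph{J. Fluid Mech.} 56, 1972.

\end{thebibliography}

\end{document}
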